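\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CSP}{\textnormal{\textsc{CSP}}}
\newcommand{\VCSP}{\textnormal{\textsc{VCSP}}}
\newcommand{\MinCSP}{\textnormal{\textsc{MinCSP}}}
\newcommand{\MinCostCSP}{\textnormal{\textsc{MinCostCSP}}}
\newcommand{\MinUnCut}{\textnormal{\textsc{Min~UnCut}}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\Feas}{\mathrm{Feas}}
\newcommand{\Zero}{\mathrm{Zero}}
\newcommand{\dist}{\mathrm{dist}}
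\newcommand{\gap}{\mathrm{gap}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\vol}{\mathrm{vol}}

\title{A Dichotomy for the Polylogarithmic Approximability of\\ General-Valued Constraint Satisfaction Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which \emph{general-valued constraint satisfaction problems} admit a polylogarithmic approximation. Let $\Gamma$ be any finite set of cost functions on a $d$-element domain, with values in $\mathbb{Q}_{\ge0}\cup\{\infty\}$. We prove that either $\VCSP(\Gamma)$ has a deterministic $O(\log^{4d}n)$-approximation, or it is NP-hard to approximate within every polylogarithmic factor and quasi-NP-hard to approximate within $2^{\log^{1-\epsilon}n}$. The two cases are separated by a decidable condition on polymorphisms. The theorem covers minimum cost, minimum solution and minimum deletion problems with arbitrary hard constraints. Its approximable side includes languages of unbounded width, and its proof does not use Unique Games. Finally, we give a language on $2q+1$ labels, with a conservative majority polymorphism, whose approximation ratio is at least the $q$-th power of that of \MinUnCut. The exponent in our ratio must therefore grow linearly with $d$, unless \MinUnCut{} has an $O(\log^{\epsilon}n)$-approximation for every $\epsilon>0$.
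\end{abstract}

\section{Introduction}

A constraint satisfaction problem (CSP) asks for an assignment of labels to variables that obeys a list of local constraints. Once the domain of labels and the set of allowed relations are fixed and finite, the problem is either in P or NP-complete. This was conjectured by Feder and Vardi~\cite{FV} and proved by Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk}. The dividing line is drawn by \emph{polymorphisms}, the operations that combine solutions into new solutions.

The minimization variants of the CSP have a common generalization, the \emph{general-valued} CSP (\VCSP). Here one minimizes a sum of local cost functions, and an infinite cost expresses a hard constraint. Special cases include \MinCSP, where one counts violated constraints; \MinCostCSP, where all constraints are hard and each variable has its own costs for the labels; and minimum solution problems, where the costs of the labels are fixed in advance. Exact minimization is understood for every finite language~\cite{KO,KKR}. Approximation is much less well understood. Over the Boolean domain, Khanna, Sudan, Trevisan and Williamson~\cite{KSTW} classified \MinCSP{} and Min-Ones, and their list has a large gap. On one side are problems such as minimum cut, vertex cover, \MinUnCut{} and Min 2CNF Deletion, all approximable within $O(\sqrt{\log n})$~\cite{ACMM}. On the other side are Nearest Codeword, Min Horn Deletion and harder problems, for which even almost polynomial ratios are out of reach.

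Over larger domains, research has concentrated on constant factors and on subclasses of the \VCSP. A \emph{near-unanimity} (NU) polymorphism is necessary for a constant ratio in the finite-valued case~\cite{DKM} and, as DeHaan, Huang and Lee showed~\cite{DHL}, for \MinCostCSP. They also found a three-element language with an NU polymorphism that is as hard as \MinUnCut. So it is natural to ask which level of approximability polymorphisms do characterize, and whether the Boolean gap persists over all domains.

In this work we answer both questions for the whole class of general-valued CSPs.

\paragraph{Our contribution}
For a cost function $\phi$, let $\Feas(\phi)$ and $\Zero(\phi)$ be the sets of tuples of finite cost and of zero cost. For a language $\Gamma$, let $\Gamma_0$ consist of all these relations. We may assume that $\Gamma_0$ is a core, since passing to the core affects ratios only by a constant factor. A \emph{safe chain} for $\Gamma$ is a sequence $g_1,\dots,g_m$ of idempotent ternary polymorphisms of $\Gamma_0$ that satisfy the identities
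\begin{equation}\label{eq:chain}
g_1(x,x,y)=x,\qquad g_i(x,y,y)=g_{i+1}(x,x,y)\quad(1\le i<m),\qquad g_m(x,y,y)=y,
\end{equation}
and for which, applying the operations coordinatewise,
\begin{equation}\label{eq:safe}
g_i(\mathbf z,\mathbf c,\mathbf z)\in\Zero(\phi)\qquad\text{for all } i\le m,\ \phi\in\Gamma,\ \mathbf z\in\Zero(\phi),\ \mathbf c\in\Feas(\phi).
\end{equation}
Recall that a \emph{Siggers polymorphism} is what places a decision CSP on the tractable side of the Bulatov--Zhuk theorem.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite general-valued language on $d$ labels such that $\Gamma_0$ is a core.
\begin{enumerate}
\item[(a)] If $\Gamma_0$ has a Siggers polymorphism and $\Gamma$ has a safe chain, then $\VCSP(\Gamma)$ has a deterministic polynomial-time $O(\log^{4d}n)$-approximation.
\item[(b)] Otherwise $\VCSP(\Gamma)$ has no $O(\log^c n)$-approximation for any constant $c$ unless $\mathrm P=\mathrm{NP}$. It has no $2^{\log^{1-\epsilon}n}$-approximation for any $\epsilon>0$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.
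\end{enumerate}
It is decidable which case holds.
\end{theorem}

Case (a) goes beyond languages with an NU polymorphism. For instance, the hard constraints may encode linear equations while the costs encode odd cycle transversal (Example~\ref{ex:mixed}).

Over the Boolean domain the exponent $1/2$ suffices for all the approximable problems listed above. Our second result shows that over larger domains logarithmic losses can multiply.

\begin{theorem}\label{thm:power}
For every $q\ge1$ there is a language $\Delta_q$ of binary relations on $2q+1$ labels, with a conservative majority polymorphism, such that the following holds for every nondecreasing function $\rho$. A $\rho(n)$-approximation for $\MinCostCSP(\Delta_q)$ yields a $\rho(n^{O(q)})^{1/q}$-approximation for \MinUnCut.
\end{theorem}

Replacing $4d$ in Theorem~\ref{thm:main} by anything below $\frac12\lfloor\frac{d-1}2\rfloor$ would therefore improve on~\cite{ACMM}. An exponent $o(d)$ would give \MinUnCut{} an $O(\log^\epsilon n)$-approximation for every $\epsilon>0$. We do not determine the best exponent for an individual language, nor which languages have a constant ratio.

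As an application, we specialize the criterion to the two classes studied in~\cite{DHL,DKM}. There it turns into the NU condition.

\begin{corollary}\label{cor:nu}
Assume $\mathrm P\ne\mathrm{NP}$. For a finite set of relations $\Delta$, the problem $\MinCostCSP(\Delta)$ has a polylogarithmic approximation if and only if $\Delta$ has a conservative NU polymorphism. For a finite-valued language $\Gamma$ such that $\Gamma_0$ is a core, $\VCSP(\Gamma)$ has one if and only if $\Gamma_0$ has an NU polymorphism.
\end{corollary}

\paragraph{Related work}
The closest earlier results concern constant factors. Building on~\cite{DHL}, Kozik and \v{Z}ivn\'y~\cite{KZ} proved a constant-factor dichotomy for \MinCostCSP{} with a conservative majority polymorphism, with hardness under the Unique Games Conjecture. They also showed, using an observation of Brady, that no term condition describes that boundary. Hell, Mastrolilli, Nevisi and Rafiey~\cite{HMNR} treat homomorphisms to connected graphs. For finite-valued languages, constant ratios are tied to the basic LP relaxation~\cite{EVW,DKM}. A recent preprint~\cite{OAI} proves that \MinUnCut{} is NP-hard to approximate within any constant. Robust algorithms for bounded-width and NU languages~\cite{BKrobust,DKKMMO} violate few constraints when the optimum violates very few, but their loss is not linear and does not by itself give a polylogarithmic ratio.

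Our proofs borrow several ideas. Shrinking domains by consistent retractions is due to Mar\'oti (see~\cite{Bulcons}). The relation behind our hardness gadget is a variant of one that Barto and Kazda~\cite{BKaz} use to test absorption. Our consistency condition is modeled on Kozik's $pq$-consistency~\cite{Koz}, and Lemma~\ref{lem:two} is an argument in the style of tame congruence theory~\cite{HM}. We cut directed metrics by region growing~\cite{LR,GVY}, organized around light balls as in~\cite{BNW}. Well-separated thresholds are combined with absorption in~\cite{BKrobust,KZ}.

\paragraph{Organization of the paper}
Section~\ref{sec:prelim} contains definitions and the algebraic results that we quote. Section~\ref{sec:algo} gives the algorithm. Section~\ref{sec:hard} proves the rest of Theorem~\ref{thm:main}, and Theorem~\ref{thm:power}. Section~\ref{sec:app} derives Corollary~\ref{cor:nu}.

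\section{Preliminaries}\label{sec:prelim}

\subsection{CSP, VCSP, and MinCostCSP}

Let $D$ be a set of $d$ \emph{labels}. For a finite set $\Delta$ of relations on $D$, the problem $\CSP(\Delta)$ asks whether a conjunction of constraints from $\Delta$ has a solution. In $\MinCostCSP(\Delta)$ the input also gives a cost in $\mathbb Q_{\ge0}\cup\{\infty\}$ to every variable-label pair, and we seek a solution of least total cost.

\begin{definition}
A \emph{general-valued language} is a finite set $\Gamma$ of functions from powers of $D$ to $\mathbb Q_{\ge0}\cup\{\infty\}$. It is \emph{finite-valued} if the value $\infty$ does not occur. An instance of $\VCSP(\Gamma)$ is a sum of \emph{terms} $w_j\phi_j(\mathbf x_j)$, where $w_j>0$ is rational, $\phi_j\in\Gamma$, and the \emph{scope} $\mathbf x_j$ is a tuple from a set $V$ of $n$ variables. An assignment $V\to D$ is \emph{feasible} if its cost is finite. A \emph{$\rho(n)$-approximation} is a polynomial-time algorithm that returns an assignment of cost at most $\rho(n)\cdot\Opt$ whenever the optimum $\Opt$ is finite.
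\end{definition}

The language is fixed, and implicit constants may depend on it. After merging equal terms, an instance has $n^{O(1)}$ terms. We scale $\Gamma$ so that its positive finite values lie in an interval $[1,\kappa]$.

\begin{observation}\label{obs:kappa}
If $\sigma'$ is feasible and every term that vanishes at $\sigma$ also vanishes at $\sigma'$, then the cost of $\sigma'$ is at most $\kappa$ times the cost of $\sigma$.
\end{observation}

\subsection{Polymorphisms}

An operation on $D$ is a \emph{polymorphism} of $\Delta$ if every relation of $\Delta$ is closed under applying it coordinatewise. An operation $f$ is \emph{idempotent} if $f(x,\dots,x)=x$, and \emph{conservative} if it always returns one of its arguments. It is an \emph{NU operation} if its arity is at least $3$ and it returns $x$ whenever all arguments but at most one equal $x$. A ternary NU operation is a \emph{majority}. A \emph{Siggers operation} satisfies $f(x,y,z,x)=f(y,x,y,z)$.

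We call $\Delta$ a \emph{core} if all its unary polymorphisms are bijections. Let $h$ be a unary polymorphism of $\Gamma_0$ with smallest range. The restriction of $\Gamma_0$ to this range is a core, and applying $h$ to an assignment multiplies its cost by at most $\kappa$. So $\Gamma$ and its restriction have the same approximability up to the factor $\kappa$, and the core assumption in Theorem~\ref{thm:main} loses no generality.

We quote three theorems. A relation is \emph{pp-definable} from $\Delta$ if it can be defined using relations of $\Delta$, equality, conjunction and existential quantification.

\begin{theorem}[\cite{BKKR,Gei}]\label{thm:galois}
A nonempty relation preserved by all idempotent polymorphisms of $\Delta$ is pp-definable from $\Delta$ and the unary relations $\{a\}$, $a\in D$.
\end{theorem}

\begin{theorem}[\cite{Bul,Zhuk}; see \cite{BKW} for this form of the criterion]\label{thm:BZ}
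Let $\Delta$ be a core. If $\Delta$ has a Siggers polymorphism, then $\CSP(\Delta\cup\{\{a\}:a\in D\})$ is in $\mathrm P$. Otherwise $\CSP(\Delta)$ is NP-complete.
\end{theorem}

A \emph{chain} is a sequence of idempotent ternary operations satisfying~\eqref{eq:chain}. It is a \emph{directed J\'onsson chain} if moreover $g_i(x,y,x)=x$ for all $i$. Such a chain yields J\'onsson terms in the usual sense~\cite{KKMM}, so Barto's theorem applies to it.

\begin{theorem}[\cite{Barto}]\label{thm:barto}
If a finite set of relations on a finite domain has a directed J\'onsson chain of polymorphisms, then it has an NU polymorphism.
\end{theorem}

Fix a $k$-ary NU operation $f$. A \emph{subuniverse} is a set closed under $f$, and a \emph{polynomial} is an operation composed from $f$, variables and constants. A subset $B$ of a subuniverse $A$ \emph{absorbs} $A$ if $f(a_1,\dots,a_k)\in B$ whenever all $a_i$ lie in $A$ and at most one lies outside $B$. We use two standard facts.
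\begin{enumerate}
\item[(A1)] Singletons absorb. If some relations in a pp-definition over subuniverses are replaced by absorbing subsets, then the new relation absorbs the old one.
\item[(A2)] If finitely many sets absorb $A$ and every $k-1$ or fewer of them intersect, then all of them intersect.
\end{enumerate}
For (A2), take a minimal subfamily with empty intersection. It has at least $k$ members, and applying $f$ to $k$ points that each miss only one member, a different one each time, gives a point in all of them.

We write composition of binary relations from left to right, as $RS$. A relation $R$ is \emph{idempotent} if $RR=R$, and $a$ is a \emph{loop} of $R$ if $(a,a)\in R$. If $R$ is idempotent on a finite set and $(a,c)\in R$, then there is a loop $b$ with $(a,b),(b,c)\in R$, because a long $R$-path from $a$ to $c$ repeats an element.

\section{An algorithm for languages with a safe chain}\label{sec:algo}

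This section proves Theorem~\ref{thm:main}(a). We first use the decision algorithm of Theorem~\ref{thm:BZ} to shrink the domains until the instance has an NU polymorphism. We then solve a covering LP that gives a \emph{length} to each soft constraint, and round it in $d$ rounds. Round $s$ fixes every variable that can be confined to $s$ labels by soft constraints of small total length. To make these choices consistent with one another and with earlier rounds, we stretch the lengths near a few cuts. The main step is Lemma~\ref{lem:block}, which shows that this stretching blocks long chains of inferences.

\subsection{Reducing to near-unanimity instances}

\begin{definition}
Fix $k\ge3$ and a finite family of disjoint sets, called \emph{sorts}. Each sort has at most $d$ elements and carries a $k$-ary NU operation, always written $f$. An \emph{NU instance} has a set $V$ of variables $x$, each with a sort $D_x$, and a set $Y$ of \emph{soft} variables. Each $y\in Y$ has a scope of bounded length in $V$, a domain $D_y$ that is a subuniverse of the product of the sorts in its scope, a nonempty subuniverse $Z_y\subseteq D_y$, and a weight $w_y\ge0$. Binary constraints require that the $i$-th entry of the value of $y$ equal the value of the $i$-th variable of its scope. The goal is a solution minimizing the total weight of those $y$ whose value lies outside $Z_y$. We put $N=|V|+|Y|$.
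\end{definition}

\begin{lemma}\label{lem:reduce}
Under the hypothesis of Theorem~\ref{thm:main}(a), $\VCSP(\Gamma)$ reduces in polynomial time to NU instances with $N=n^{O(1)}$, losing a factor $\kappa^2$ in the ratio. The arity $k$ and the sorts depend only on $\Gamma$.
\end{lemma}

\begin{proof}
Let $S\ne\varnothing$ be the set of feasible assignments, and let $g_1,\dots,g_m$ be a safe chain. A \emph{retraction} is a family $e=(e_x)_{x\in V}$ of maps $D\to D$ with $e_x\circ e_x=e_x$, such that $e(S)\subseteq S$ and every term that vanishes at $\sigma\in S$ vanishes at $e(\sigma)$. We maintain a retraction $e$, initially the identity. Let $D_x$ be the projection of $e(S)$ to $x$. By Theorem~\ref{thm:BZ} we can compute the projection of $e(S)$ to any bounded set of variables, with a witness for each tuple.

For a nonempty word $u$ over $\{1,\dots,m\}$, define operations at each variable $x$ by
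\[
\hat g_i(a,b,c)=e_x(g_i(a,b,c)),\qquad \hat g_{iu}(a,b,c)=\hat g_i(a,\hat g_u(a,b,c),c),\qquad h_u(a,b)=\hat g_u(a,b,a).
\]
They preserve $e(S)$ and are idempotent on $D_x$. Since $h_{uv}(a,b)=h_u(a,h_v(a,b))$, the restrictions of the $h_u$ to $D_x$ form a semigroup of bounded size. By~\eqref{eq:safe} and induction on $u$, for all $\sigma,\sigma'\in S$, every term that vanishes at $\sigma$ vanishes at $h_u(\sigma,\sigma')$.

Suppose that $a\mapsto h_u(a,b)$ is not injective on $D_x$ for some $x$, $u$ and $b\in D_x$. Only words of bounded length need to be tested. Find $\sigma'\in e(S)$ with $\sigma'(x)=b$. The map $\sigma\mapsto h_u(e(\sigma),\sigma')$ acts coordinatewise, and its $d!$-th iterate is a retraction. Replacing $e$ by it shrinks $D_x$ and enlarges no domain. After at most $dn$ such steps, all the maps $a\mapsto h_u(a,b)$ are injective.

Now let $h$ be an idempotent element of the semigroup at $x$. Then
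\[
h(a,h(a,b))=h(a,b)=h(h(a,b),h(a,b)),
\]
so $h(a,b)=a$ by injectivity. By Ramsey's theorem there is a constant $M$ such that every word $u$ of length $M$ has a factor representing an idempotent element. Hence $h_u(a,b)=a$ on $D_x$ for all such $u$. By induction on the length, the operations $\hat g_u$ with $|u|=M$, in lexicographic order, satisfy~\eqref{eq:chain}. So they form a directed J\'onsson chain on every $D_x$.

There are only finitely many algebras consisting of a nonempty subset of $D$ and a directed J\'onsson chain of length $m^M$. Let $\Pi$ be their product, and let $\ell\ge2$ bound the arities in $\Gamma$. Apply Theorem~\ref{thm:barto} to all invariant relations of $\Pi$ of arity at most $\ell$. The resulting NU operation preserves the kernels of the projections, so it induces an NU operation $f$ on each factor. These operations preserve every invariant relation among at most $\ell$ factors, with repetition allowed, because its preimage is an invariant relation of $\Pi$. Take disjoint copies of the factors as the sorts.

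For each term $w_j\phi_j(\mathbf x_j)$ create a soft variable $y$ of weight $w_j$. Let $D_y$ be the projection of $e(S)$ to $\mathbf x_j$, and let $Z_y=D_y\cap\Zero(\phi_j)$. Both sets are preserved by the $\hat g_i$, hence by $f$. Solutions of the new instance are feasible, and their true cost lies between their new cost and $\kappa$ times it. By Observation~\ref{obs:kappa}, one of them has true cost at most $\kappa\Opt$. If some $Z_y$ is empty, replace it by $D_y$. This subtracts the same nonnegative amount from every new cost, so any ratio achieved afterwards also holds before.
\end{proof}

It remains to approximate NU instances within $O(\log^{4d}N)$.

\subsection{A weak consistency condition}

In this subsection $J$ is a decision instance. Its domains $K_x$ are nonempty subuniverses of sorts, and its relations are preserved by $f$. It is \emph{subdirect} if each relation projects onto the full domain in every coordinate. A \emph{step} is a constraint together with an ordered pair of distinct coordinates. A \emph{walk} $p$ is a sequence of steps, each starting at the variable where the previous one ends. We write $[p]$ for the composition of the corresponding binary projections, and $B+p$ for the image of a set $B$ under $[p]$. Fix $\omega$ such that $R^\omega$ is idempotent for every binary relation $R$ on a sort.

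\begin{definition}
A subdirect instance is \emph{untwisted} if the following holds for all closed walks $p,q$ at a common variable, where $R=[pq]^\omega$: whenever $a,b$ are loops of $R$ and $(a,b)\in R[p]R$, we have $(a,b)\in R$.
\end{definition}

An \emph{absorbing restriction} of $J$ is a subdirect instance obtained by keeping some of the variables and constraints, and replacing their domains and relations by absorbing subsets.

\begin{lemma}\label{lem:inherit}
An absorbing restriction of an untwisted instance is untwisted.
\end{lemma}

\begin{proof}
Use primes for the restriction. Let $a,b$ be loops of $R'$ with $(a,b)\in R'[p]'R'$. Then $(a,b)\in R$. Since $R'$ absorbs $R$, we have $(f(a^{i+1},b^{j}),f(a^{i},b^{j+1}))\in R'$ whenever $i+j+1=k$; exponents denote repeated arguments. These pairs lead from $a$ to $b$, and $R'$ is transitive.
\end{proof}

A \emph{tree} over $J$ is an instance made of copies of variables and constraints of $J$ whose incidence graph is a tree. If $J$ is subdirect, a solution of a subtree extends to the whole tree. Now suppose that we replace some relations of a subdirect $J$ by absorbing subsets, or add absorbing unary constraints, and that every tree over the new instance has a solution. Then enforcing arc consistency leaves nonempty domains, each of which is the set of values at a node of some tree. By (A1), the result is an absorbing restriction of $J$.

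\begin{lemma}\label{lem:solve}
Every untwisted instance has a solution.
\end{lemma}

\begin{proof}
If all domains are singletons, they form a solution. Otherwise, by Lemma~\ref{lem:inherit} and induction, it suffices to find $x$ and a proper absorbing $B\subset K_x$ such that every tree remains solvable when copies of $x$ are confined to $B$.

For $\varnothing\ne B\subsetneq K_x$, let $\tau(B)$ be the least number of entries outside $B$ in a tuple of $K_x^k$ that $f$ maps outside $B$. Let $\tau^*$ be the maximum over all $x$ and $B$. Singletons show that $\tau^*\ge2$, so all maximizers absorb. Lifting tuples along a walk shows that $\tau(B+p)\ge\tau(B)$ whenever $B+p$ is a proper subset of its domain. We can therefore choose a maximizer $(x,B)$ with the following property: whenever $B+q$ is proper, some walk $q'$ back to $x$ has $B+q+q'=B$.

Among closed walks $p$ at $x$ with $B+p=B$, choose one for which the set
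\[
X=\{c\in K_x:\{c\}+p\not\subseteq B\}
\]
is minimal. Note that $X\cap B=\varnothing$. We claim that
\begin{equation}\label{eq:X}
\text{for every closed walk $q$ at $x$, either } B+q=K_x \text{ or } (B+q)\cap X=\varnothing .
\end{equation}
Suppose that $B+q$ is proper and contains $c\in X$. Take $q'$ as above and put $R=[pqq']^\omega$, so that $R$ maps $B$ onto $B$. The analogue of $X$ for the walk $(pqq')^\omega$ is contained in $X$, so it equals $X$. Thus $R$ takes $c$ outside $B$, and it does so through a loop $b\notin B$. Also $c\in B+pq$, and every element of $B$ is reached by $R$ from a loop in $B$. So some loop $a\in B$ has $(a,b)\in R[pq]R$. But $(a,b)\notin R$, which contradicts untwistedness.

Suppose now that confining a set $\Lambda$ of copies of $x$ to $B$ makes a tree unsolvable, and let $\Lambda$ be minimal. Pick $v_0\in\Lambda$, attach a fresh copy of the walk $p$ ending at $v_0$, and call its start the root. For $\Lambda'\subseteq\Lambda\setminus\{v_0\}$, let $C(\Lambda')$ be the set of values at the root when only $\Lambda'$ is confined to $B$. By minimality of $\Lambda$, we have $\varnothing\ne C(\Lambda\setminus\{v_0\})\subseteq X$. Each set $C(\{v\})$ has the form $B+q$ and meets $X$, so it equals $K_x$ by~\eqref{eq:X}. Hence a minimal $\Lambda'$ with $C=C(\Lambda')\neq K_x$ contains two nodes $v_1,v_2$.

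Take a tuple with $\tau(C)\le\tau^*$ entries outside $C$ that $f$ maps outside $C$. Extend each entry to a solution of the tree, as follows. For entries in $C$, keep all of $\Lambda'$ in $B$. For the first entry outside $C$, keep $\Lambda'\setminus\{v_1\}$ in $B$, and for the remaining ones keep $\Lambda'\setminus\{v_2\}$ in $B$. At each node of $\Lambda'$, fewer than $\tau^*$ of these solutions leave $B$. Applying $f$ gives a solution with $\Lambda'$ in $B$ and the root outside $C$, a contradiction.
\end{proof}

We will also need to locate a violation on a long walk by looking at few positions.

\begin{lemma}\label{lem:select}
On every walk $p$ in a subdirect instance one can select $O(1)$ positions, including both ends, with the following property. Let $\alpha$ give each selected position a label from its domain, and suppose that the pair of labels at the ends is not in $[p]$. Then either $\alpha$ violates a step between two selected positions, or there is a subwalk from a selected position $v$ to a selected position $v'$, with equal domains, whose relation $R$ is idempotent and has loops $a,b$ such that
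\[
(a,\alpha(v))\in R,\qquad(\alpha(v'),b)\in R,\qquad(a,b)\notin R.
\]
\end{lemma}

\begin{proof}
Simon's theorem~\cite{Simon} says that, for a morphism from words to a fixed finite semigroup, every word has a factorization tree of bounded height in which each inner node either has two children or has all its children mapped to the same idempotent. Apply it to the semigroup of binary relations on the union of the sorts. For a single step select its two ends. For an inner node select the positions chosen for its first and last child.

Argue by induction on the height. If $\alpha$ violates the first or the last child, we are done. Otherwise there are at least three children, all with the same idempotent relation $R$. Let $v,v'$ be the ends of the subwalk formed by the middle children. Its relation is $R$, and the two projections of $R$ coincide because consecutive children share a variable. Choose a loop $a$ between the first label and $\alpha(v)$, and a loop $b$ between $\alpha(v')$ and the last label. Then $(a,b)\notin R$ by transitivity.
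\end{proof}

\subsection{The linear program}

Fix a solvable NU instance. A \emph{gadget} is a finite multigraph whose vertices are copies of variables and whose edges are copies of the binary constraints, in which some copies of soft variables are \emph{marked}. A \emph{solution} of the gadget satisfies its edges and gives each marked copy of $y$ a value in $Z_y$. It \emph{respects} a partial assignment $P$ of $V$ if it gives the value $P(x)$ to every copy of every $x$ on which $P$ is defined. The \emph{width} of a gadget is its treewidth. Gluing two gadgets at one vertex does not increase the larger width, and identifying two vertices of a gadget increases its width by at most one. For $\nu:Y\to[0,1]$, the \emph{length} $\nu(G)$ of a gadget is the sum of $\nu$ over its marked vertices. We put $\val(\nu)=\sum_y w_y\nu(y)$.

\begin{lemma}\label{lem:dp}
Fix $r$ and $m$. Given $\nu$, $P$, variables $x_1,\dots,x_m$ and $Q\subseteq\prod_i D_{x_i}$, consider the gadgets of width at most $r$ with copies $v_i$ of $x_i$ such that every solution respecting $P$ maps $(v_1,\dots,v_m)$ into $Q$. In polynomial time we can compute the least length of such a gadget, and the number of marked copies of each $y$ in a shortest one.
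\end{lemma}

\begin{proof}
Build the gadget along a nice tree decomposition. The boundary of a partial gadget consists of the current bag and those $v_i$ that have already left it. Its \emph{signature} records the variables on the boundary, their roles, and the relation that solutions respecting $P$ induce there. There are $N^{O(1)}$ signatures. The operations are adding a vertex or an edge, dropping a vertex from the bag with or without marking it, and joining two partial gadgets along their bags. Each computes a signature from at most two others, and lengths add. Knuth's extension of Dijkstra's algorithm~\cite{Knuth} finds a cheapest derivation of every signature. These derivations have polynomial depth, so the multiplicities have polynomially many bits.
\end{proof}

Guess the largest weight $w^*$ paid by an optimal solution, with $w^*=0$ if it pays nothing. Our LP is
\[
\begin{array}{lll}
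\text{minimize}&\val(\nu)&\\
\text{subject to}&\nu(G)\ge1&\text{for every unsolvable gadget $G$ of width at most $d+1$},\\
&\nu(y)=0&\text{if } w_y>w^*,\\
&0\le\nu(y)\le1&\text{for all } y\in Y.
\end{array}
\]
Lemma~\ref{lem:dp} with $Q=\varnothing$ is a separation oracle, so the ellipsoid method solves this LP. The indicator of the soft variables paid for by the optimal solution is feasible. After solving, raise $\nu(y)$ to at least $1/N$ whenever $w_y\le w^*$. Then $\val(\nu)\le2\Opt$. From now on every length function takes values in $\{0\}\cup[1/N,1]$.

\subsection{Cutting and stretching}

Fix $\nu$ and $r\ge2$. In this subsection all gadgets have width at most $r-1$. An \emph{event} at a variable $x\in V\cup Y$ is a pair $(x,Q)$ with $Q\subseteq D_x$. The distance $\dist((x,Q),(x',Q'))$ is the least length of a gadget with copies $v,v'$ of $x,x'$, possibly equal, in which every solution that maps $v$ into $Q$ maps $v'$ into $Q'$. This directed distance may be infinite. It satisfies the triangle inequality, by gluing, and Lemma~\ref{lem:dp} computes it.

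\begin{definition}
A \emph{cut} is an integer-valued function $\psi$ on events such that $\dist(E,E')=0$ implies $\psi(E)\ge\psi(E')$. It passes \emph{within $t$} of an event $F$ if there are events $E,E'$ with
\[
\dist(E,F)\le t,\qquad\dist(F,E')\le t,\qquad\psi(E)<\psi(E').
\]
Let $\gap(y)\in(0,\infty]$ be the least $t$ such that $\psi$ passes within $t$ of some event at $y$. The \emph{stretched} lengths are
\[
\nu^\psi(y)=\min\left\{1,\ \frac{\nu(y)}{\min\{1,\gap(y)\}}\right\}\ \ge\ \nu(y).
\]
\end{definition}

\begin{lemma}\label{lem:cuts}
The following cuts can be found in polynomial time.
\begin{enumerate}
\item[(a)] A cut with $\val(\nu^\psi)\le O(\log^3N)\,\val(\nu)$ such that $\psi(E)=\psi(E')$ implies $\dist(E,E')\le1/2$.
\item[(b)] Given a set $\Sigma$ of events and a constant $\delta>0$, a cut with $\val(\nu^\psi)\le O(\log N)\,\val(\nu)$ that equals $0$ on $\Sigma$ and $1$ on every $E$ with $\dist(\Sigma,E)>\delta$.
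\end{enumerate}
\end{lemma}

\begin{proof}
For each $y$ with $\nu(y)>0$, each event $F$ at $y$, and each $t=2^j\nu(y)<2$ with $j\ge0$, create a \emph{demand} $(F,t)$ of weight $w_y\nu(y)/t$. Its \emph{volume} is $t$ times its weight, so the total volume is $U=O(\log N)\val(\nu)$. The demand is \emph{hit} if $\psi$ passes within $t$ of $F$. If $\gap(y)<1$, then the demand at $y$ with the least $t\ge\gap(y)$ and a suitable $F$ is hit, and it has weight at least $w_y\nu^\psi(y)/2$. So $\val(\nu^\psi)$ is at most $\val(\nu)$ plus twice the weight of the hit demands.

(b) Let $\psi(E)=0$ if $\dist(\Sigma,E)\le\lambda$, and $\psi(E)=1$ otherwise. A demand $(F,t)$ is hit only if $|\dist(\Sigma,F)-\lambda|\le t$. Averaged over $\lambda\in(0,\delta)$, the hit weight is at most $2U/\delta$. Take the best of the polynomially many resulting cuts.

(a) Let $M=O(N)$ be the number of events. We refine an ordered partition of the events, starting from a single class, and finally let $\psi(E)$ be the position of the class of $E$. To split a class $C$, call $E\in C$ \emph{out-light} if at most half of $C$ is within distance $1/4$ from $E$, and \emph{in-light} if at most half of $C$ is within distance $1/4$ to $E$. First each out-light $E$ in turn claims all unclaimed events of $C$ within some distance $\lambda_E\in(0,1/4)$ from it. Then each in-light event does the same with distances to it. Any two events left unclaimed are at distance at most $1/2$, and these events form a final class. Order the parts as follows: the out-pieces in order of creation, the final class, and the in-pieces in reverse order of creation. Recurse on the pieces. The recursion has depth $O(\log M)$.

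If this split places $E$ strictly before $E'$, then either $E$ joined an out-piece while $E'$ stayed unclaimed, or $E'$ joined an in-piece while $E$ stayed unclaimed. Neither can happen when $\dist(E,E')=0$, so $\psi$ is a cut.

It remains to choose the radii. For a demand $(F,t)$ let $I=\{E:\dist(E,F)\le t\}$ and $O=\{E':\dist(F,E')\le t\}$. As long as the demand is not hit, at most one class meets both $I$ and $O$, and only a split of that class can hit it. Assign the demand to that class. Let $U_C$ be the volume assigned to $C$. If $U_C=0$, any radii will do.

Otherwise, in the first phase, all demands assigned to $C$ start \emph{live}. A live demand \emph{dies} at the first center $E$ with $\dist(E,F)\le\lambda_E+t$. No event of $I$ is claimed before then. If moreover $\dist(E,F)\le\lambda_E-t$, then all of $O\cap C$ has been claimed by the end of that turn. So this phase hits the demand only if, when it dies, $\lambda_E$ lies in its interval $[\dist(E,F)-t,\dist(E,F)+t]$. For the current center $E$, let $\vol(\lambda)$ be $U_C/M$ plus the sum, over live demands, of the weight times the measure of the part of the interval lying in $[0,\lambda]$. Since $U_C/M\le\vol\le3U_C$, some $\lambda_E\in(0,1/4)$ that is not an endpoint of an interval satisfies $\vol'(\lambda_E)\le O(\log M)\vol(\lambda_E)$. It is easy to find, as $\vol$ is piecewise linear. The derivative is the weight of the live demands whose interval contains $\lambda_E$. A demand contributes to $\vol(\lambda_E)$ only when it dies, so $\sum_E\vol(\lambda_E)\le3U_C$.

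The first phase thus hits weight $O(\log M)U_C$, and the second phase is symmetric. Summing over classes and levels gives $O(\log^2M)\,U$.
\end{proof}

Stretching affects only soft variables that have an event near the cut. We must show that an inference across the cut really depends on such variables. The next lemma supplies the algebraic tool.

\begin{lemma}\label{lem:two}
Let $f$ be an NU operation on a finite set, preserving a partial order, and let $a_0\not\le b_0$. Then there are unary polynomials $h,e$ such that $a=h(a_0)\not\le b=h(b_0)$, and $e$ has range $\{a,b\}$ and fixes $a$ and $b$.
\end{lemma}

\begin{proof}
Call a pair $(u,v)$ \emph{bad} if $u\not\le v$. By finiteness, $(a_0,b_0)$ has a bad image $(a,b)$ under a polynomial $h$ such that every bad polynomial image of $(a,b)$ can be mapped back to $(a,b)$ by a polynomial. Let $e$ be a polynomial fixing $a$ and $b$ whose range $T$ is as small as possible. Passing to an iterate, assume $e\circ e=e$. We work on $T$ with the NU operation $e\circ f$, again written $f$.

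A unary polynomial $p$ of $T$ is a permutation if and only if $p(a)\not\le p(b)$. Indeed, a monotone permutation of a finite poset is an order automorphism. Conversely, a bad image can be mapped back to $(a,b)$, so $p$ is injective by the minimality of $T$.

Let $l$ be least such that $a\not\le f(b^l,a^{k-l})$, and put $m(x,y)=f(y^{l-1},x,a^{k-l})$. Then $m(x,a)=a$ for all $x$, and $a\le m(a,b)$, while $a\not\le m(b,b)$. So $m(\cdot,b)$ is a permutation. Moreover $m(x,\cdot)$ is a permutation for each $x$ in the set $W=\{x:a\not\le m(x,b)\}$, which contains $b$. Let
\[
p(x)=m(x,m(x,\dots m(x,b)\dots)),
\]
with $|T|!$ occurrences of $m$. Then $p(x)=b$ for all $x\in W$, and $p(a)\ge a$ by monotonicity. Hence $p(a)\not\le p(b)$, so $p$ is a permutation and $W=\{b\}$. As $m(\cdot,b)$ is a permutation, exactly one element of $T$ fails to be above $a$, namely $b$. Dually, only $a$ fails to be below $b$. A third element would lie between $a$ and $b$, so $T=\{a,b\}$.
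\end{proof}

\begin{lemma}[Blocking lemma]\label{lem:block}
Let $\psi$ be a cut. Let $x_0,\dots,x_m\in V$, and let $K_i\subseteq D_{x_i}$ be subuniverses with $K_0=K_m$. For $1\le i\le m$, let $G_i$ be a gadget with $\nu^\psi(G_i)<2^{-d}$ and with two distinct chosen vertices, copies of $x_{i-1}$ and $x_i$. Suppose that the solutions of $G_i$ induce on them a relation $R_i$ whose projections are $K_{i-1}$ and $K_i$. Suppose also that $R=R_1\cdots R_m$ is idempotent and has loops $a,b$ with $(a,b)\notin R$. Then there are events $E_i=(x_i,Q_i)$ such that
\begin{enumerate}
\item[(i)] $Q_i$ contains every $c$ with $(a,c)\in RR_1\cdots R_i$, and no $c$ with $(c,b)\in R_{i+1}\cdots R_mR$;
\item[(ii)] $\psi(E_0)\ge\psi(E_1)\ge\dots\ge\psi(E_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The loops of $R$ form a subuniverse $L$, on which $R$ is a preorder preserved by $f$. Apply Lemma~\ref{lem:two} to the quotient poset and lift the polynomials to $L$. We obtain equivalence classes $A,B$ with no pair of $R$ from $A$ to $B$, and polynomials $h,e$ of $L$ with
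\[
h(a)\in A,\quad h(b)\in B,\quad e(L)\subseteq A\cup B,\quad e(A)\subseteq A,\quad e(B)\subseteq B.
\]
Changing the arguments of $e\circ f$ from $A$ to $B$ one at a time, we find $l+l'+1=k$ with
\begin{equation}\label{eq:pivot}
e(f(A^{l+1},B^{l'}))\subseteq A,\qquad e(f(A^{l},B^{l'+1}))\subseteq B.
\end{equation}

Glue the gadgets in series, and let $v_i$ be the chosen copy of $x_i$. A \emph{run} from $u\in L$ to $u'\in L$ consists of $u$, $u'$ and a solution $t$ of the glued gadget with $(u,t(v_0))\in R$ and $(t(v_m),u')\in R$. Runs are closed under $f$. Every solution of a single $G_i$ extends to a run, two runs that agree at $v_i$ can be spliced there, and each $u\in L$ has a run from $u$ to $u$. Since $RRR=R$,
\begin{equation}\label{eq:norun}
\text{no run leads from $A$ to $B$.}
\end{equation}
For a vertex $v$, let $F(v)$ be the set of values at $v$ of runs starting in $A$. Call $v$ \emph{blind} if some run ending in $B$ has its value at $v$ in $F(v)$.

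\emph{Step 1: relaxing the gadgets.} Suppose that $v$ is a vertex of $G_i$ that is not blind, and that some run $t$ has $t(v)\in F(v)$ but $t(v_i)\notin F(v_i)$. Replace $G_i$ by two copies of itself glued at $v$, taking $v_{i-1}$ from the first copy and $v_i$ from the second. The relation $R$ in the definition of a run stays as it was. Every old run gives a new run, and the relation induced by the new gadget still has projections $K_{i-1}$ and $K_i$. So the listed properties of runs persist. So does~\eqref{eq:norun}: the two halves of a new run from $A$ to $B$ would extend to two old runs showing that $v$ is blind. The set $F(v_i)$ grows strictly, and no $F(v_j)$ shrinks. Hence this process stops after doubling each gadget at most $d$ times. At that point $\nu^\psi(G_i)<1$ for all $i$, and
\begin{equation}\label{eq:sat}
t(v)\in F(v)\ \Longrightarrow\ t(v_i)\in F(v_i)\qquad\text{for every run $t$ and every non-blind vertex $v$ of $G_i$.}
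\end{equation}

\emph{Step 2: erasing the blind vertices.} A unary polynomial whose constants are runs defines a map on the full domain of every vertex, and a map on $L$ at each end. It sends runs to runs. It also preserves each edge constraint and each mark separately. Lift $h$ and $e$ to such polynomials by replacing each constant $u$ with a run from $u$ to $u$.

Let $v$ be blind. Take a run $t$ starting in $A$ and a run $t'$ ending in $B$ with $t(v)=t'(v)$. After applying $e$ to both, we may assume by~\eqref{eq:norun} that $t$ leads from $A$ to $A$ and $t'$ from $B$ to $B$. Put
\[
p_v(z)=e\bigl(f(t^{\,l},z,t'^{\,l'})\bigr).
\]
By~\eqref{eq:pivot}, at both ends $p_v$ maps $A$ into $A$ and $B$ into $B$. By near-unanimity, it is constant at $v$. Let $\pi$ be $h$ followed by all the $p_v$, in any order. At both ends $\pi(a)\in A$ and $\pi(b)\in B$. At each blind vertex $\pi$ is constant, and its value there is the value of some run.

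\emph{Step 3: the events.} For each vertex $v$, let $E(v)$ be the event, at the variable of $v$, whose set is $\pi^{-1}(F(v))$. Put $E_i=E(v_i)$. If $(a,c)\in RR_1\cdots R_i$, then $c$ is the value at $v_i$ of a run starting at $a$, so $\pi(c)\in F(v_i)$. If $(c,b)\in R_{i+1}\cdots R_mR$, then $\pi(c)$ is the value at $v_i$ of a run ending in $B$, so $\pi(c)\notin F(v_i)$ by splicing and~\eqref{eq:norun}. This proves (i).

Let $G_i^-$ be $G_i$ with the marks on blind vertices removed, and let $\ell=\nu(G_i^-)$. If $t$ is a solution of $G_i^-$, then $\pi(t)$ is a solution of $G_i$, and so extends to a run. By splicing, if $t$ satisfies $E_{i-1}$ then it satisfies $E(v)$ for every vertex $v$ of $G_i$. By~\eqref{eq:sat}, if $t$ satisfies $E(v)$ for a non-blind $v$ then it satisfies $E_i$. So for every marked vertex $v$ of $G_i^-$,
\[
\dist(E_{i-1},E(v))\le\ell\qquad\text{and}\qquad\dist(E(v),E_i)\le\ell,
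\]
and also $\dist(E_{i-1},E_i)\le\ell$. Suppose that $\psi(E_{i-1})<\psi(E_i)$. Then $\ell>0$, and every $y$ with a marked copy in $G_i^-$ has $\gap(y)\le\ell$, so $\nu^\psi(y)\ge\nu(y)/\ell$. Summing over the marks gives $\nu^\psi(G_i^-)\ge1$, a contradiction. This proves (ii).
\end{proof}

\subsection{The rounding algorithm}

\begin{definition}
A pair $(\nu,P)$ of a length function and a partial assignment of $V$ is \emph{$(r,s)$-good} if every gadget $G$ of width at most $r$ with $\nu(G)<1$ has the following two properties.
\begin{enumerate}
\item[(G1)] $G$ has a solution respecting $P$.
\item[(G2)] At every copy of a variable $x\in V$ not assigned by $P$, the solutions of $G$ take at least $s$ values. Here the solutions need not respect $P$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:round}
Let $2\le r\le d+1$ and $1\le s\le d$. From an $(r,s)$-good pair $(\nu,P)$ we can compute in polynomial time an $(r-1,s+1)$-good pair $(\nu',P')$ with $\val(\nu')\le O(\log^4N)\,\val(\nu)$.
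\end{lemma}

\begin{proof}
Let $c$ be a constant, depending only on $k$ and the sorts, that will be specified in Claim~\ref{cl:three}. Choose a constant $\delta>0$ and put $\theta_i=(k(d+1))^i\delta$, so that $k\delta<2^{-d}$ and $\theta_{cd+1}<1$.

Let $\mu\ge\nu$ be a length function. A gadget is \emph{$\mu$-cheap} if it has width at most $r-1$ and $\mu$-length at most $\delta$. An unassigned $x\in V$ is \emph{$\mu$-active} if some $\mu$-cheap gadget $\Phi_x$ has a copy of $x$ at which its solutions take at most $s$ values. Call this set of values $K_x$. By (G2) it has exactly $s$ elements. Gluing two such gadgets shows that it depends neither on $\Phi_x$ nor on $\mu$.

We define two decision instances $J(\mu)$ and $J^P(\mu)$ on the $\mu$-active variables, with domains $K_x$. Each has one constraint for every $\mu$-cheap gadget $G$ and every list of at most $k-1$ distinct vertices of $G$ that are copies of active variables. In $J(\mu)$ the constraint allows those tuples from the domains that extend to a solution of $G$. In $J^P(\mu)$ the solution must also respect $P$. By (A1), each relation of $J^P(\mu)$ absorbs its counterpart in $J(\mu)$.

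Gluing $\Phi_x$ to each listed vertex gives a gadget of $\mu$-length at most $k\delta$ that induces exactly the relation in $J(\mu)$. By (G2), $J(\mu)$ is subdirect. These glued gadgets are the ones we use when applying Lemma~\ref{lem:block} to a walk in $J(\mu)$. Lemma~\ref{lem:dp} computes the active variables and, for each scope, the intersection of the relations of $J^P(\mu)$ on it. All these relations are preserved by $f$. So whenever $J^P(\mu)$, or a part of it, has a solution, local consistency finds one in polynomial time~\cite{FV}.

Let $\psi$ be the cut from Lemma~\ref{lem:cuts}(a), and put $\nu_1=\nu^\psi$.

\begin{claim}\label{cl:one}
$J(\nu_1)$ is untwisted.
\end{claim}

\begin{proof}
Suppose that closed walks $p,q$ at $x$ and loops $a,b$ of $R=[pq]^\omega$ violate the definition. Then $(a,b)\notin R$, and some $z\in K_x$ has $(a,z)\in R[p]$ and $(z,b)\in R$. Apply Lemma~\ref{lem:block} to $2^d$ consecutive copies of the walk $(pq)^\omega$. Two of the $2^d+1$ boundaries of these copies receive the same event $E=(x,Q)$. Let $E'=(x,Q')$ be the event at the position reached by following $p$ from the earlier of the two. By (i), $z\in Q'\setminus Q$. By (ii), $\psi(E')=\psi(E)$, so $\dist(E',E)\le1/2$.

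Take a gadget witnessing this distance, identify its two chosen vertices, and glue $\Phi_x$ there. The result has width at most $r$ and $\nu$-length below $1$. It confines that vertex to $K_x\setminus\{z\}$, which contradicts (G2).
\end{proof}

We still have to reconcile the new choices with $P$. For a $\nu_1$-active $x$, let $H_x^i$ consist of those $z\in K_x$ such that, in every gadget of width at most $r-1$ and $\nu$-length at most $\theta_i$, every copy of $x$ takes the value $z$ in some solution respecting $P$. These sets decrease with $i$, and Lemma~\ref{lem:dp} computes them. For $0\le i\le cd$, call $x$ \emph{$i$-stable} if $H_x^i=H_x^{i+1}$. Each $x$ is unstable for at most $d$ values of $i$.

\begin{claim}\label{cl:two}
For each $i$, the part of $J^P(\nu_1)$ induced on the $i$-stable variables has a solution $\alpha_i$.
\end{claim}

\begin{proof}
For a stable $x$, let $\Phi_x^i$ be $\Phi_x$ glued to one gadget excluding each label of $K_x\setminus H_x^i$. Its $\nu$-length is at most $(d+1)\theta_i\le\theta_{i+1}$. At the chosen vertex, its solutions take exactly the values $K_x$, by (G2). Its solutions respecting $P$ take exactly the values $H_x^i$, by stability. So $H_x^i$ is nonempty by (G1) and absorbs $K_x$ by (A1).

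Now take a constraint on stable variables, and glue $\Phi_x^i$ to each listed vertex. The $\nu$-length is at most $\delta+(k-1)(d+1)\theta_i\le\theta_{i+1}$. By stability, the relation in $J^P(\nu_1)$, restricted to the sets $H_x^i$, projects onto each of them. These restricted relations form an absorbing restriction of $J(\nu_1)$, so Claim~\ref{cl:one} and Lemmas~\ref{lem:inherit} and~\ref{lem:solve} give a solution.
\end{proof}

Let $\Sigma_i$ be the set of events $(x,Q)$ such that $x$ is $i$-stable and $\alpha_i(x)\in Q$. Measuring distances by $\nu_1$, let $\psi_i$ be the cut given by Lemma~\ref{lem:cuts}(b) for $\Sigma_i$ and $\delta$. If $x$ is $i$-stable, then
\begin{equation}\label{eq:sep}
\psi_i(x,Q)=0\ \text{ if }\alpha_i(x)\in Q,\qquad\psi_i(x,Q)=1\ \text{ if }\alpha_i(x)\notin Q.
\end{equation}
For the second statement, note that a $\nu_1$-cheap gadget deriving $(x,Q)$ from an event of $\Sigma_i$ defines a constraint that $\alpha_i$ satisfies, so it exists only if $\alpha_i(x)\in Q$. Put $\nu_2=\max_i\nu_1^{\psi_i}$. Then $\val(\nu_2)\le O(\log^4N)\val(\nu)$. Since $\nu_2\ge\nu_1$, the instances for $\nu_2$ are parts of those for $\nu_1$.

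\begin{claim}\label{cl:three}
$J^P(\nu_2)$ has a solution.
\end{claim}

\begin{proof}
If every tree over $J^P(\nu_2)$ has a solution, then arc consistency yields an absorbing restriction of $J(\nu_1)$, and Lemmas~\ref{lem:inherit} and~\ref{lem:solve} apply. So suppose that some tree has no solution. By (A2), it remains unsolvable when all but at most $k-1$ \emph{special} constraints are relaxed to their versions in $J(\nu_2)$. Let $T$ be the smallest subtree of the incidence graph containing the special constraints. Call a node of $T$ a \emph{junction} if it is special or has degree at least $3$ in $T$. As $T$ has at most $k-1$ leaves, it consists of $O(k)$ junctions and $O(k)$ walks in $J(\nu_2)$ that connect them.

Select the variable nodes that are junctions or belong to junction constraints. On each walk, select the positions given by Lemma~\ref{lem:select}. For each step between two of these positions, also select the other variable nodes of its constraint. The number of selected nodes is bounded by a constant, which we take as $c$. There are $cd+1$ values of $i$, so for one of them all the selected variables are $i$-stable.

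The assignment $\alpha_i$ satisfies all junction constraints, and all steps between selected positions of a walk. If it also satisfied the relation $[p]$ of every walk $p$, then by subdirectness the tree would have a solution. So Lemma~\ref{lem:select} gives a subwalk, between copies of stable variables $x$ and $x'$, with an idempotent relation $R$ and loops $a,b$ such that $(a,\alpha_i(x))\in R$, $(\alpha_i(x'),b)\in R$ and $(a,b)\notin R$. Apply Lemma~\ref{lem:block} to this subwalk, with lengths $\nu_1$ and cut $\psi_i$. By (i), the first event contains $\alpha_i(x)$ and the last one omits $\alpha_i(x')$. By~\eqref{eq:sep}, $\psi_i$ is $0$ on the first and $1$ on the last. This contradicts (ii).
\end{proof}

Let $P'$ extend $P$ by a solution of $J^P(\nu_2)$, and put $\nu'=\min\{1,\nu_2/\delta\}$. A gadget $G$ of width at most $r-1$ with $\nu'(G)<1$ is $\nu_2$-cheap. Its solutions respecting $P$ form a nonempty subuniverse. Each newly assigned vertex defines an absorbing subset of it, and any $k-1$ of these intersect by the definition of $J^P(\nu_2)$. So (G1) follows from (A2). A variable that is still unassigned is not $\nu_2$-active, which gives (G2) with $s+1$.
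\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply Lemma~\ref{lem:reduce}. For the correct guess of $w^*$, the LP gives a $(d+1,1)$-good pair $(\nu,\varnothing)$ with $\val(\nu)\le2\Opt$. Apply Lemma~\ref{lem:round} $d$ times. Each round increases bit lengths only polynomially. We obtain a $(1,d+1)$-good pair $(\nu,P)$ with $\val(\nu)\le O(\log^{4d}N)\Opt$.

By (G2) for one-vertex gadgets, $P$ assigns all of $V$. Consider the star formed by a soft variable $y$ and copies of the variables in its scope. Without a mark it has length $0$, so (G1) shows that $P$ maps the scope into $D_y$. With $y$ marked, (G1) shows that $P$ maps the scope into $Z_y$ unless $\nu(y)=1$. So $P$ defines a solution of cost at most $\val(\nu)$. We try every $w^*$ for which the LP is feasible and return the best solution found.
\end{proof}

\section{Safe chains as a necessary condition for polylogarithmic approximability}\label{sec:hard}

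\subsection{From a missing chain to a gadget}

A \emph{test} is a triple $(\phi,\mathbf z,\mathbf c)$ with $\phi\in\Gamma$, $\mathbf z\in\Zero(\phi)$ and $\mathbf c\in\Feas(\phi)$. A chain of polymorphisms of $\Gamma_0$ \emph{passes} the test if $g_i(\mathbf z,\mathbf c,\mathbf z)\in\Zero(\phi)$ for all $i$.

\begin{lemma}\label{lem:local}
If each test is passed by some chain, then $\Gamma$ has a safe chain.
\end{lemma}

\begin{proof}
Start with the chain consisting of the middle projection, and treat the tests one at a time. To treat $(\phi,\mathbf z,\mathbf c)$, replace each member $h$ of the current chain by the sequence
\[
h_i(x,y,z)=g_i\bigl(h(x,x,z),\,h(x,y,z),\,h(x,z,z)\bigr),
\]
where $g_1,g_2,\dots$ is a chain passing $(\phi,\mathbf z,h(\mathbf z,\mathbf c,\mathbf z))$. The identities for the $g_i$ show that this sequence links $h(x,x,z)$ to $h(x,z,z)$, so the result is a chain. Since $h_i(x,y,x)=g_i(x,h(x,y,x),x)$, it passes the new test. It still passes the earlier tests, because the $g_i$ preserve all the sets $\Zero(\phi')$.
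\end{proof}

View binary operations on $D$ as tuples in $D^{d^2}$, and call such tuples \emph{states}. Let $\mathbf u$ and $\mathbf v$ be the first and the second projection. For a test $(\phi,\mathbf z,\mathbf c)$ define
\[
W=\bigl\{\bigl(g(\mathbf z,\mathbf c,\mathbf z),\ g(\mathbf u,\mathbf u,\mathbf v),\ g(\mathbf u,\mathbf v,\mathbf v)\bigr): g\text{ an idempotent ternary polymorphism of }\Gamma_0\bigr\}.
\]
Read a triple in $W$ as an arc between two states, colored by its first entry. A chain passing the test is exactly a path from $\mathbf u$ to $\mathbf v$ whose colors all lie in $\Zero(\phi)$. By Lemma~\ref{lem:local}, the existence of a safe chain is therefore decidable. So is the existence of a Siggers polymorphism, by exhaustive search.

Suppose that $\Gamma$ has no safe chain, and fix a test passed by no chain. Let $U$ be the set of states reachable from $\mathbf u$ by arcs with colors in $\Zero(\phi)$. Then:
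\begin{enumerate}
\item[(W1)] $W$ contains $(\mathbf z,\mathbf u,\mathbf u)$, $(\mathbf c,\mathbf u,\mathbf v)$ and $(\mathbf z,\mathbf v,\mathbf v)$, which come from the three projections.
\item[(W2)] $\mathbf u\in U$ and $\mathbf v\notin U$, and every arc leaving $U$ has its color outside $\Zero(\phi)$.
\end{enumerate}
The relation $W$ is preserved by all idempotent polymorphisms of $\Gamma_0$, so Theorem~\ref{thm:galois} applies to it.

\subsection{Proof of Theorem~\ref{thm:main}(b)}

A \emph{Label Cover} instance is a bipartite multigraph with edge set $\mathcal E$, an alphabet $\{1,\dots,m\}$, and a partial map $\pi_e$ of the alphabet for each edge $e=(i,j)$. A labeling satisfies $e$ if $\pi_e$ maps the label of $i$ to the label of $j$. The \emph{value} is the largest fraction of edges that can be satisfied.

\begin{theorem}[\cite{DS,Raz}]\label{thm:LC}
For every $c$, it is NP-hard to distinguish Label Cover instances of size $n$ and value $1$ from those of value at most $\log^{-c}n$. For every $\epsilon>0$, the same holds with $2^{-\log^{1-\epsilon}n}$ in place of $\log^{-c}n$, under quasi-polynomial-time reductions. Here the size includes the alphabet.
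\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Constraints from $\Gamma_0$ can be simulated in $\VCSP(\Gamma)$. For $\Feas(\phi')$, use the term $\phi'$ with a weight so small that all such terms together cost at most $1$ when feasible. For $\Zero(\phi')$, use $\phi'$ with a weight larger than any cost that we will accept. If $\Gamma_0$ has no Siggers polymorphism, then either of the stated approximations would decide $\CSP(\Gamma_0)$ in this way, which is NP-complete by Theorem~\ref{thm:BZ}.

So assume that there is no safe chain, and take $\phi$ and $W$ as above. Given a Label Cover instance, create for each vertex $i$ and letter $a$ a tuple of variables $\mathbf x_{i,a}$, with the term $\deg(i)\,\phi(\mathbf x_{i,a})$. For each edge $e=(i,j)$, create tuples of variables for states $\mathbf s_0,\dots,\mathbf s_m$, with $\mathbf s_0=\mathbf u$ and $\mathbf s_m=\mathbf v$. For each letter $b$ impose two constraints:
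\begin{itemize}
\item there is an arc of $W$ from $\mathbf s_{b-1}$ to $\mathbf s_b$ with color $\mathbf x_{j,b}$;
\item there is a path in $W$ from $\mathbf s_{b-1}$ to $\mathbf s_b$ whose colors are the tuples $\mathbf x_{i,a}$ with $\pi_e(a)=b$, in increasing order of $a$. If there is no such $a$, this means $\mathbf s_{b-1}=\mathbf s_b$.
\end{itemize}

These constraints are pp-definable from $\Gamma_0$ and constants. Remove equalities by identifying variables. To remove constants, add a variable $t_a$ for each $a\in D$, use it in place of the constant $a$, and impose $R(t_{a_1},t_{a_2},\dots)$ for every $R\in\Gamma_0$ and $(a_1,a_2,\dots)\in R$. In any solution, the values of the $t_a$ define a unary polymorphism of the core $\Gamma_0$, hence an automorphism. Applying its inverse corrects the constants, and does not change which tuples lie in $\Zero(\phi)$. Finally, simulate the constraints from $\Gamma_0$ as above. This gives an instance of $\VCSP(\Gamma)$ of polynomial size.

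Suppose that a labeling satisfies all edges. Set $\mathbf x_{i,a}=\mathbf c$ if $a$ is the label of $i$, and $\mathbf x_{i,a}=\mathbf z$ otherwise. On each edge $(i,j)$, let the state switch from $\mathbf u$ to $\mathbf v$ at the label of $j$. There both constraints contain exactly one color $\mathbf c$, and elsewhere they contain only $\mathbf z$. By (W1) all constraints hold, so $\Opt\le2\kappa|\mathcal E|+1\le3\kappa|\mathcal E|$.

Conversely, take an assignment of cost at most $3\kappa\rho|\mathcal E|$, and let $L_i=\{a:\mathbf x_{i,a}\notin\Zero(\phi)\}$. On each edge $e=(i,j)$, some $b$ has $\mathbf s_{b-1}\in U$ and $\mathbf s_b\notin U$. By (W2), $b\in L_j$, and some $a\in L_i$ has $\pi_e(a)=b$. The average of $|L_i|+|L_j|$ over the edges is at most $3\kappa\rho$, so at least half of the edges have $|L_i||L_j|\le9\kappa^2\rho^2$. Choosing labels at random from the lists shows that the value is at least $1/(18\kappa^2\rho^2)$. A $\rho$-approximation thus distinguishes value $1$ from smaller values than this, and Theorem~\ref{thm:LC} gives both hardness statements.
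\end{proof}

\subsection{Majority languages that need a large exponent}

In weighted \emph{odd cycle transversal} (OCT), we delete a set of vertices of least weight and properly color the rest with $0$ and $1$. The reduction of~\cite{DHL} for their three-element language, which subdivides each edge twice, maps \MinUnCut{} to weighted OCT and preserves the cost. We nest $q$ copies of OCT, so that the price of deleting a vertex is to solve a further copy.

\begin{proof}[Proof of Theorem~\ref{thm:power}]
The labels are $0_j$ and $1_j$, of \emph{level} $j$, for $1\le j\le q$, and a label $*$ of level $q+1$. For $0\le j\le q$, let $S_j$ relate two labels if they are equal or both have level greater than $j$. For $j\ge1$, let $T_j=S_{j-1}\setminus\{(0_j,0_j),(1_j,1_j)\}$. The language $\Delta_q$ consists of these relations.

Let $m(a,b,c)$ return the repeated argument if there is one, and otherwise the first argument of highest level. This is a conservative majority. If at least two arguments have level greater than $j$, so does the output. If exactly one does, it is returned unless the other two are equal. It follows that $m$ preserves $S_j$. For $T_j$ it remains to rule out that two triples, related entrywise, both give the same label of level $j$, say $0_j$. If one triple contains $0_j$ twice, then in those two positions the other has either $1_j$ twice or a label of higher level, and it does not give $0_j$. Otherwise both triples have distinct entries and highest level $j$. Their first entries of level $j$ are then in the same position, so they differ.

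Let $G$ be an OCT instance with vertex weights $w$. The variables are the $q$-tuples of vertices of $G$. Impose $S_j$ between tuples that agree in the first $j$ entries. Impose $T_j$ between tuples that agree in the first $j-1$ entries and have adjacent $j$-th entries. The label $*$ costs $w(v_1)\cdots w(v_q)$ at $(v_1,\dots,v_q)$, and all other labels are free.

Given an OCT solution, label a tuple by the color of its first undeleted entry, at the level given by the position of that entry, and by $*$ if all its entries are deleted. This satisfies all constraints, so the optimum is at most $\Opt(G)^q$.

Conversely, take any solution. Call a prefix of length $j$ \emph{open} if its extensions have level greater than $j$. By $S_j$, if a prefix is not open then all its extensions carry the same label. The empty prefix is open. For an open prefix $p$ of length $j-1$, the constraints $T_j$ show that $\{v:pv\text{ is open}\}$ is an odd cycle transversal of $G$. Let $\beta$ be the least weight among these polynomially many transversals. Weigh a prefix by the product of the weights of its entries. By induction, the open prefixes of length $j$ have total weight at least $\beta^j$. So the solution costs at least $\beta^q$, and a $\rho$-approximate solution yields a transversal of weight $\beta\le\rho^{1/q}\Opt(G)$.
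\end{proof}

\section{Application: MinCostCSP and finite-valued CSPs}\label{sec:app}

We use the known fact that a core with an NU polymorphism, or more generally a weak NU polymorphism, has a Siggers polymorphism (see~\cite{BKW}). A \emph{weak NU} operation is an idempotent operation for which $f(x,\dots,x,y,x,\dots,x)$ does not depend on the position of $y$.

\begin{proof}[Proof of Corollary~\ref{cor:nu}]
A $k$-ary NU polymorphism $f$ of $\Gamma_0$ gives the directed J\'onsson chain $g_i(x,y,z)=f(x^{k-i},y,z^{i-1})$, $1\le i\le k$, and such a chain is safe. By Theorems~\ref{thm:main} and~\ref{thm:barto}, it therefore suffices to show that in both settings every safe chain satisfies $g_i(a,b,a)=a$.

The problem $\MinCostCSP(\Delta)$ is $\VCSP(\Gamma)$ for the following $\Gamma$. It has the relations of $\Delta$ and all unary relations as hard constraints, and for each $c\in D$ a unary function equal to $1$ at $c$ and $0$ elsewhere. The polymorphisms of $\Gamma_0$ are the conservative polymorphisms of $\Delta$, so $\Gamma_0$ is a core. Condition~\eqref{eq:safe} gives $g_i(a,b,a)\ne c$ for every $c\ne a$, as required.

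Now let $\Gamma$ be finite-valued, and fix $a,b\in D$. Let $\beta:D\to D$ send $a$ to $b$ and fix all other labels. Since all tuples are feasible, \eqref{eq:safe} shows that $x\mapsto g_i(x,\beta(x),x)$ is a polymorphism of $\Gamma_0$. It fixes every label other than $a$, and it is a bijection because $\Gamma_0$ is a core. So it fixes $a$.
\end{proof}

For minimum solution problems, and hence for general-valued CSPs, the criterion cannot be simplified in this way.

\begin{example}\label{ex:mixed}
Let $D=\{a,b,0,1\}$, where the labels $0,1$ cost $1$ and the labels $a,b$ are free. Allow the hard constraints
\[
D^2\setminus\{(a,a),(b,b)\}\quad\text{and}\quad\{(a,a,a),(b,b,b)\}\cup\{(x,y,z)\in\{0,1\}^3:x\oplus y\oplus z=c\}\quad(c=0,1).
\]
The first relation encodes OCT. The language $\Gamma_0$ is a core, and it expresses linear equations on $\{0,1\}$, so it has neither an NU polymorphism nor bounded width. Let $g$ return $a$ or $b$ if that label occurs at least twice among its three arguments. Otherwise let it return the middle argument if that lies in $\{0,1\}$, and the first argument in $\{0,1\}$ if not. Then $g$ alone is a safe chain. Redefining $g$ as $x\oplus y\oplus z$ on $\{0,1\}^3$ gives a weak NU polymorphism. By Theorem~\ref{thm:main}, the problem has a polylogarithmic approximation.
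\end{example}

\end{document}
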